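\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}

\title{Pythagoras numbers of finite extensions and of rational function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
{\let\thefootnote\relax\footnote{2020 Mathematics Subject Classifications 11E25, 12D15, 11E81, 55R40}}

\begin{abstract}
We prove that the Pythagoras number of $F(X)$, and that of any algebraic extension of $F$, is at most four times the Pythagoras number of the field $F$. This answers a question posed in Lam's book of 1973. We also construct fields for which adjoining one variable raises the Pythagoras number by an arbitrarily large amount.
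\end{abstract}

\section{Statements}

In characteristic two every sum of squares is a square, so we exclude that characteristic. Homology and cohomology are taken with $\Z/2$ coefficients.

\begin{definition}
\begin{enumerate}
\item The {\bf Pythagoras number} $p(F)$ of a field $F$ is the least $p$ such that every sum of squares in $F$ is a sum of $p$ squares, or $\infty$ if there is none.
\item A field $L$ is {\bf nonreal} if $-1$ is a sum of squares in $L$, and {\bf real} otherwise. The {\bf level} $s(L)$ of a nonreal field is the least number of squares with sum $-1$.
\end{enumerate}
\end{definition}

The level of a nonreal field is a power of two, and $s(L) \le p(L) \le s(L)+1$ (\cite{Lam05}, Chapter XI). For real fields the two invariants are linked by the following criterion, which we quote from Theorem 3.5 of \cite{BVG09}.

\begin{theorem}[Pfister; Becher and Van Geel]\label{criterion}
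For a real field $F$ and $k \ge 0$, the following are equivalent.
\begin{itemize}
\item $p(F(X)) \le 2^{k+1}$.
\item $s(L) \le 2^k$ for every nonreal finite extension $L$ of $F$.
\item $p(L) < 2^{k+1}$ for every real finite extension $L$ of $F$.
\end{itemize}
\end{theorem}

Cassels \cite{Cas64} showed that $p(F(X)) \ge p(F)+1$ when $F$ is real. Lam asked whether $p(F(X))$ can be bounded above in terms of $p(F)$, and in particular whether it is finite when $p(F)$ is (\cite{Lam73}, Question 8, p.~334). The problem is still listed as open in the September 2026 version of \cite{BDG26}, where it is Question 1.1.

The general estimate available so far is $p(L) \le [L:F]\, p(F)$ (\cite{Pfi95}, Chapter 7, Proposition 1.13). It depends on the degree, so it gives nothing in Theorem~\ref{criterion}. Bounds on $p(F(X))$ have instead required special base fields, such as real function fields \cite{Pfi67}, number fields and their function fields \cite{Pou71, Jan16}, or power series fields \cite{Ben20}. It is also enough that $F(\sqrt{-1})$ have finite cohomological $2$-dimension (see \cite{BDG26}). The weaker problem of bounding $p(F(X,Y))$ in terms of $p(F(X))$ is Question 1.3 of \cite{BDG26}, and is solved there when $p(F(X)) = 2$.

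Our main result answers both questions for all fields.

\begin{theorem}\label{main}
Let $F$ be a field with $p(F) < 2^k$.
\begin{itemize}
\item Every nonreal algebraic extension of $F$ has level at most $2^k$.
\item Every algebraic extension of $F$ has Pythagoras number less than $2^{k+1}$.
\item $p(F(X)) \le 2^{k+1}$.
\end{itemize}
\end{theorem}

The least admissible $k$ satisfies $2^k \le 2p(F)$. Using this value and iterating gives the following.

\begin{corollary}
For every field $F$ we have $p(F(X)) \le 4\,p(F)$. An extension of $F$ of transcendence degree $n$ has Pythagoras number at most $4^{n+1} p(F)$.
\end{corollary}

For example, if $F$ is pythagorean, meaning $p(F)=1$, then three squares suffice in its algebraic extensions and four suffice in $F(X)$.

Our second result concerns lower bounds. Section 2 of \cite{BDG26} records as an open question whether $p(F(X))$ can ever exceed $p(F)+2$.

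\begin{theorem}\label{sharp}
Let $r$ be a power of two. There is a real field $F$ with $p(F) \le 3r$ which has a finite extension of level $4r$. Consequently $p(F(X)) \ge 4r+1$, and some real finite extension of $F$ has Pythagoras number at least $4r$.
\end{theorem}

Taking $r=2$ gives $p(F) \le 6$ and $p(F(X)) \ge 9$, and larger $r$ show that $p(F(X)) - p(F)$ is unbounded. Taking $4r = 2^k$ shows, for each $k \ge 2$, that none of the three bounds in Theorem~\ref{main} can be replaced by a smaller power of two.

Theorem~\ref{main} follows from two statements about a classical compact space.

\begin{definition}
Let $F$ be real. Its {\bf real holomorphy ring} $H = H(F)$ consists of the $x \in F$ for which there is an integer $n$ with $-n \le x \le n$ in every ordering. Each ordering $<$ defines a ring homomorphism $H \to \R$, by
\[ x \mapsto \sup\{ q \in \Q : q < x \}. \]
The {\bf space of real places} $M = M(F)$ is the set of these homomorphisms, with the topology of pointwise convergence.
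\end{definition}

This space is Hausdorff, and it is compact because it is a continuous image of the space of orderings. We view elements of $H$ as continuous functions on $M$. They form a $\Q$-algebra which separates points, so they are dense in $C(M,\R)$ by the Stone-Weierstrass theorem. An element which is positive on $M$ is totally positive, that is, positive in every ordering. By Artin's theorem \cite{Art27} it is then a sum of squares. For more on $H$ and $M$ see \cite{Dub70, Bec82}.

We write $\dim$ for covering dimension. Thus $\dim M \le d$ means that every finite open cover has a finite open refinement in which each point lies in at most $d+1$ sets.

\begin{theorem}\label{dimension}
For every real field $F$ we have $\dim M(F) \le p(F)$.
\end{theorem}

\begin{proof}
We may assume $p = p(F)$ is finite. A compact Hausdorff space has dimension at most $p$ if and only if every continuous map from it to $\R^{p+1}$ is a uniform limit of maps which miss the origin (\cite{Pea75}, Proposition 3.3.2). By density, it suffices to approximate the map given by a vector $x \in H^{p+1}$.

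Equip $F^{p+1}$ with the dot product, which is anisotropic. There is a vector $y = (y_1, \ldots, y_p, 0)$ with $y \cdot y = x \cdot x$. Either the identity or the reflection along $x-y$ is an isometry taking $y$ to $x$. It takes the last basis vector to some $e \in F^{p+1}$ with $e \cdot e = 1$ and $e \cdot x = 0$. The coordinates of $e$ lie between $-1$ and $1$ in every ordering, so they belong to $H$. For rational $\delta > 0$, the map $x + \delta e$ is within $\delta$ of $x$, and its squared length $x \cdot x + \delta^2$ is nowhere zero on $M$.
\end{proof}

\begin{theorem}\label{level}
Let $F$ be a real field with $\dim M(F) \le d$, and let $L$ be a nonreal finite extension of $F$. There is a totally positive $u \in F$ such that $-u$ is a sum of $d+2$ squares in $L$. Hence
\[ s(L) \le p(F) + d + 1. \]
\end{theorem}

When $F = \Q$ the space $M$ is a point, and this derives the classical bound $s(L) \le 4$ for totally imaginary number fields from Lagrange's theorem.

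One step in the proof of Theorem~\ref{level} takes the point of view of Hunter and Sinha \cite{HS26}. Following Serre, they study a mod-two cohomology class through its restrictions to order-two subgroups, which they compute from the cycle types of involutions. Orderings of $F$ correspond to conjugacy classes of order-two subgroups of its absolute Galois group. In their language, then, Artin's theorem says that an element of $F^\times$ is a sum of squares exactly when its class in $H^1(F)$ has the order-two restriction property. We build an element which is visibly a short sum of squares in $L$, and whose class agrees with that of $-1$ on every involution. It is a product of factors permuted by the Galois group, so only the factors fixed by an involution affect its sign there. We arrange for exactly one of these to be negative. This use of a product is in the spirit of the norm principles of Scharlau and Knebusch (\cite{Lam05}, Chapter VII).

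The proof of Theorem~\ref{sharp} uses Stiefel-Whitney classes and Lucas's theorem, as \cite{HS26} does. Topological lower bounds on levels go back to Dai, Lam and Peng \cite{DLP80}, in the case of rings. The tower of quadrics in the last step follows the method of Merkurjev which Hoffmann \cite{Hof99} applied to Pythagoras numbers.

\section{Proofs}

To prove Theorem~\ref{level} we first solve the equation $w_1^2 + \cdots + w_{d+1}^2 = -1$ approximately, at the complex places of $L$ lying over $M$. We then trade the error for an element of $F$. Fix a real field $F$ and a nonreal finite extension $L$.

\begin{definition}
Let $B$ be the integral closure of $H$ in $L$. Let $Z$ be the space of ring homomorphisms $B \to \C$ whose restriction to $H$ lies in $M$, with the topology of pointwise convergence.
\end{definition}

We view elements of $B$ as functions on $Z$. A root of a monic polynomial with bounded coefficients is bounded. This shows both that $Z$ is compact and that $H$ is integrally closed in $F$. Every $x \in F$ is the quotient of the elements $x/(1+x^2)$ and $1/(1+x^2)$ of $H$. Hence $F$ is the fraction field of $H$, and minimal polynomials over $F$ of elements of $B$ have coefficients in $H$.

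\begin{proposition}\label{local}
Every $\lambda \in M$ has an open neighborhood $U$ for which there is a $b \in B$ satisfying $|b^2+1| < 1/2$ at all points of $Z$ over $U$.
\end{proposition}

\begin{proof}
Let $Z_\lambda$ be the fiber of $Z$ over $\lambda$. We first show that no $\phi \in Z_\lambda$ is real-valued. Choose an ordering which defines $\lambda$, and let $O \subset F$ be the valuation ring of elements bounded by an integer in that ordering. If $x \in O$ then $\lambda(1/(1+x^2)) \neq 0$, so $O$ is the localization of $H$ at $\ker \lambda$. The localization of $B$ at $\ker\phi$ is therefore a localization of the integral closure of $O$ at a maximal ideal. It is thus a valuation ring of $L$ (\cite{EP05}, Section 3.2). In $L$ there is a nontrivial equation $\sum x_j^2 = 0$. Dividing by a term of least value and reducing gives such an equation in the residue field, which therefore cannot embed in $\R$.

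Any finite set of distinct homomorphisms $B \to \C$ is separated by a single element, since a $\Q$-vector space is not a finite union of proper subspaces. Each element of $B$ takes at most $[L:F]$ values on $Z_\lambda$. So $Z_\lambda$ is finite, and some $b_0 \in B$ is injective on it. Complex conjugation acts on $Z_\lambda$ without fixed points, so the values of $b_0$ there form conjugate pairs of non-real numbers.

The Lagrange polynomial which sends the values in the upper half-plane to $i$ and the others to $-i$ has real coefficients. Let $Q$ be a close approximation to it with rational coefficients, and put $b = Q(b_0)$. Then $|b^2+1| < 1/2$ on $Z_\lambda$. The set of points of $Z$ where this inequality fails is compact, and we take $U$ to be the complement of its image in $M$.
\end{proof}

The dimension of $M$ controls the number of squares needed to patch these local solutions.

\begin{proposition}\label{approx}
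If $\dim M \le d$, there are $w_1, \ldots, w_{d+1} \in B$ such that
\[ |w_1^2 + \cdots + w_{d+1}^2 + 1| < 1/2 \quad \text{on } Z. \]
\end{proposition}

\begin{proof}
Cover $M$ by finitely many open sets $U_\alpha$, with elements $b_\alpha$ as in Proposition~\ref{local}, so that each point lies in at most $d+1$ of the sets. Let $(\phi_\alpha)$ be a subordinate partition of unity. We pass to its barycentric subdivision. For a nonempty set $S$ of indices put
\[ \chi_S = |S| \cdot \max\Big(0,\; \min_{\alpha \in S} \phi_\alpha - \max_{\beta \notin S} \phi_\beta\Big), \]
where an empty maximum is zero. Listing the values of the $\phi_\alpha$ at a point in decreasing order shows that:
\begin{itemize}
\item $\sum_S \chi_S = 1$;
\item $\chi_S = 0$ if $|S| > d+1$;
\item $\chi_S \chi_{S'} = 0$ if $S \ne S'$ and $|S| = |S'|$.
\end{itemize}

For each $S$ choose $\alpha \in S$ and set $b_S = b_\alpha$, noting that $\chi_S$ vanishes outside $U_\alpha$. The continuous functions $\tilde w_j = \sum_{|S| = j} \sqrt{\chi_S}\, b_S$ on $Z$ satisfy
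\[ \Big| 1 + \sum_{j=1}^{d+1} \tilde w_j^2 \Big| = \Big| \sum_S \chi_S\, (1 + b_S^2) \Big| < 1/2. \]
Because $Z$ is compact, the inequality persists when each $\sqrt{\chi_S}$ is replaced by a sufficiently close element of $H$.
\end{proof}

We now define the product whose values on involutions we will prescribe.

\begin{definition}
Let $P = \prod_{j=1}^n (T - y_j^2)$ be a monic polynomial. Its {\bf signed-sum polynomial} is
\[ P^\#(T) = \prod_{\epsilon \in \{\pm 1\}^n} \big(T - \epsilon_1 y_1 - \cdots - \epsilon_n y_n\big). \]
\end{definition}

The product is unchanged by permutations and sign changes of the $y_j$. Its coefficients are thus integer polynomials in those of $P$. In particular $P^\#$ is defined over any commutative ring, compatibly with ring homomorphisms.

For illustration, if $P = (T-v_1)(T-v_2)$ then
\[ P^\#(c) = (c^2 + v_1 - v_2)^2 - v_1 (2c)^2. \]
By Heron's formula this is negative whenever $c$, $\sqrt{v_1}$ and $\sqrt{v_2}$ are the sides of a triangle. Both the shape of this expression and the control over its sign persist in every degree.

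\begin{proposition}\label{norm}
Let $v \in B$ satisfy $|v-1| < 1/2$ on $Z$. There are $a, b \in L$ and a totally positive $u \in F$ with $a^2 - v b^2 = -u$.
\end{proposition}

\begin{proof}
Let $P \in H[T]$ be the minimal polynomial of $v$, of degree $n$. For $\lambda \in M$, let $v_1, \ldots, v_n$ be the complex roots of $\lambda(P)$, with multiplicity. Each root defines a homomorphism from $H[v] \cong H[T]/(P)$ to $\C$, which extends to the integral extension $B$. So each $v_j$ is a value of $v$ on $Z$, and $|v_j - 1| < 1/2$.

Let $y_j$ be the square root of $v_j$ with positive real part. Since $|y_j + 1| \ge 1$ we have $|y_j - 1| < 1/2$, and so $\mathrm{Re}\, y_j > 1/2$. The multiset of the $y_j$ is stable under conjugation and depends continuously on $\lambda$. Hence $\sigma = y_1 + \cdots + y_n$ is a continuous real function on $M$. Choose $c \in H$ with
\[ \sigma - 1 < c < \sigma \quad \text{on } M. \]

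At a point $\lambda$, the value of $P^\#(c) \in H$ is the product of the $2^n$ numbers $\lambda(c) - \sum \epsilon_j y_j$. The factor with all $\epsilon_j = 1$ is real and negative. Every other factor has real part greater than $\lambda(c) - \sigma(\lambda) + 1 > 0$. Complex conjugation is an involution of the multiset of these other factors. Those it fixes are positive, and each pair it transposes has positive product. So $P^\#(c)$ is negative on $M$, and $u = -P^\#(c)$ is totally positive.

Over $L$, write $P = (T-v) P_1$. In the ring $L[y]/(y^2 - v)$, separating the factors according to the sign of $y$ gives
\[ P^\#(c) = P_1^\#(c+y)\, P_1^\#(c-y), \]
where $P_1^\# = T$ if $n=1$. Write $P_1^\#(c+y) = a + by$ with $a, b \in L$. Then $P_1^\#(c-y) = a - by$, so $P^\#(c) = a^2 - vb^2$.
\end{proof}

\begin{proof}[{\bf Proofs of Theorems~\ref{level} and \ref{main}}]
Take $w_1, \ldots, w_{d+1}$ from Proposition~\ref{approx}, and apply Proposition~\ref{norm} to $v = -\sum w_j^2$. This gives a totally positive $u \in F$ with
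\[ -u = a^2 + (bw_1)^2 + \cdots + (bw_{d+1})^2. \]
If $p(F)$ is finite then $u$ is a sum of $p(F)$ squares, not all zero. Thus zero is a nontrivial sum of $p(F) + d + 2$ squares in $L$. Dividing by a nonzero term proves Theorem~\ref{level}.

Now suppose $p(F) < 2^k$, so that $k \ge 1$. If $F$ is nonreal, each of its extensions has level at most $s(F) \le p(F)$ and Pythagoras number at most $p(F)+1$, which suffices. If $F$ is real, Theorems~\ref{dimension} and \ref{level} give
\[ s(L) \le 2p(F) + 1 < 2^{k+1} \]
for every nonreal finite extension $L$. Since levels are powers of two, $s(L) \le 2^k$, and then $p(L) \le 2^k + 1 < 2^{k+1}$. Theorem~\ref{criterion} supplies the bounds for real finite extensions and for $F(X)$. Finally, a sum of squares in an algebraic extension is a sum of squares in some finite subextension, so the bounds hold for all algebraic extensions.
\end{proof}

\bigskip

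We turn to Theorem~\ref{sharp}. The first task is to find a field of small Pythagoras number for which the element $-u$ of Theorem~\ref{level} necessarily requires many squares. The field we want will be a subfield of this one.

Fix a power of two $r$. Let $E_0 = \R(a_1, \ldots, a_{2r-1})$ be a rational function field, and define $a_{2r}$ by $a_1 + \cdots + a_{2r} = 1$.

\begin{definition}
A {\bf unit tower} is a chain of quadratic extensions $E_0 \subset E_1 \subset \cdots \subset E_t$ with $E_j = E_{j-1}(g_j)$, where $g_j^2$ is a totally positive unit of $H(E_{j-1})$. Let $E$ be the union of all unit towers in an algebraic closure of $E_0$, and let
\[ K = E\big(\sqrt{-a_1}, \ldots, \sqrt{-a_{2r}}\,\big). \]
\end{definition}

Every ordering of $E_0$ extends up a unit tower. A totally positive unit remains one in any real extension, so any two unit towers lie in a third. Thus $E$ is a real field.

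\begin{proposition}\label{smallp}
We have $p(E) \le 2r$.
\end{proposition}

\begin{proof}
Let $f = c_1^2 + \cdots + c_l^2$ be nonzero, with the $c_j$ in the top field $E_t$ of a unit tower. The Zariski closure over $\R$ of the point $[c_1 : \cdots : c_l]$ is a projective variety of dimension at most $2r-1$. So there are real linear forms $\ell_1, \ldots, \ell_{2r}$ with no common zero on it. On its real points, which form a compact set, the function $\sum \ell_j(x)^2 / \sum x_j^2$ lies between two positive rational numbers. By the Tarski-Seidenberg principle the same inequalities hold at $c$ in every real closure of $E_t$. Hence $f / \sum \ell_j(c)^2$ is a totally positive unit of $H(E_t)$, and so is a square in $E$.
\end{proof}

The main calculation for the lower bound is the following.

\begin{theorem}\label{obstruction}
If $u$ is a nonzero sum of squares in $E$, then $-u$ is not a sum of $r$ squares in $K$.
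\end{theorem}

\begin{proof}
Suppose to the contrary that
\begin{equation}\label{relation}
x_1^2 + \cdots + x_r^2 + c_1^2 + \cdots + c_l^2 = 0,
\end{equation}
where the $c_j$ lie in the top field $E_t$ of a unit tower and are not all zero, and the $x_j$ lie in $E_t(\sqrt{-a_1}, \ldots, \sqrt{-a_{2r}})$. By adding zero terms we may assume $l > r$. We will turn (\ref{relation}) into a plane bundle over a closed manifold, and compute one characteristic number in two ways.

\medskip
\noindent{\it The manifold.}
The field $E_t$ has an ordering in which all the $a_j$ are positive. For each $j$ it also has one in which only $a_j$ is negative. So $-1, a_1, \ldots, a_{2r}$ are independent modulo squares. Put
\[ K' = E_t(b_1, \ldots, b_{2r}), \qquad b_j^2 = a_j. \]
This is a real field. It is Galois over $E_t$, with group $A = \{\pm 1\}^{2r}$ acting by sign changes of the $b_j$. Let $\tau \in A$ change all signs.

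Taking $\sqrt{-a_j} = i b_j$, we can write $x_j = \xi_j + i \eta_j$ with $\xi_j, \eta_j \in K'$, where $\tau \xi_j = \xi_j$ and $\tau \eta_j = -\eta_j$. Define vectors with $r+l$ coordinates by
\[ \xi = (\xi_1, \ldots, \xi_r, c_1, \ldots, c_l), \qquad \eta = (\eta_1, \ldots, \eta_r, 0, \ldots, 0). \]
Equation (\ref{relation}) says that
\begin{equation}\label{frame}
\xi \cdot \xi = \eta \cdot \eta \quad \text{and} \quad \xi \cdot \eta = 0.
\end{equation}

Consider the rational maps to projective spaces given by
\[ [1 : b_1 : \cdots : b_{2r} : g_1 : \cdots : g_t], \qquad [c] = [c_1 : \cdots : c_l], \qquad [\xi : \eta]. \]
There is a smooth projective variety $Y$ over $\R$ with function field $K'$, on which $A$ acts and on which all three are morphisms. To obtain it, take the closure of the joint image of these maps and their $A$-translates, and resolve singularities equivariantly (\cite{Kol07}, Chapter 3).

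The $b_j$ and $g_j^{\pm 1}$ lie in $H(K')$. By Artin's theorem they are bounded on a dense subset of $Y(\R)$, and hence on all of it. So the set $W \subset Y(\R)$ where all the $g_j$ are positive is a union of components. It is stable under $A$, and $b = (b_1, \ldots, b_{2r})$ is an equivariant map $W \to S^{2r-1}$.

The field $K'$ arises from the function field of the sphere by successively adjoining the $g_j$, which are square roots of positive functions. A general point of $S^{2r-1}$ thus has one real preimage for each choice of their signs, and exactly one preimage in $W$. The involution $\tau$ covers the antipodal map, so $\overline W = W/\tau$ is a closed manifold. The induced map $\bar b : \overline W \to \RP^{2r-1}$ has degree one modulo two. If $\omega \in H^1(\overline W)$ is the class of the double cover $W$, we conclude that
\begin{equation}\label{one}
\langle \omega^{2r-1}, [\overline W] \rangle = 1.
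\end{equation}

\medskip
\noindent{\it The plane bundle.}
Let $\mathcal L \subset \overline W \times \R^l$ be the line bundle defined by $[c]$, and let $e$ be its first Stiefel-Whitney class. At each point of $W$, the map $[\xi : \eta]$ gives a nonzero pair of real vectors up to a common scalar. By (\ref{frame}) they are orthogonal and of equal length, so they span an oriented plane. The last $l$ coordinates of $\xi$ are proportional to $c$, which is a closed condition, so this plane lies in $\R^r \oplus \mathcal L$. The involution $\tau$ preserves the plane and reverses its orientation. We obtain a plane subbundle of $\R^r \oplus \mathcal L$ over $\overline W$, with total Stiefel-Whitney class $1 + \omega + h$ for some $h \in H^2(\overline W)$.

The degree $n$ part of $(1 + \omega + h)^{-1}$ is
\[ \bar w_n = \sum_{0 \le j \le n/2} \binom{n-j}{j} \omega^{n-2j} h^j. \]
If $n+1$ is a power of two, the binary expansions of $n-j$ and $j$ have no digit $1$ in common. By Lucas's theorem only the term $j=0$ then survives. Thus $\bar w_{r-1} = \omega^{r-1}$ and $\bar w_{2r-1} = \omega^{2r-1}$.

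The orthogonal complement of the plane bundle has rank $r-1$ and total class $(1+e)(1+\omega+h)^{-1}$. Therefore $\bar w_n = e\, \bar w_{n-1}$ for all $n \ge r$. Applying this for $n = r, \ldots, 2r-1$ yields
\begin{equation}\label{trade}
\omega^{2r-1} = e^r \omega^{r-1}.
\end{equation}

\medskip
\noindent{\it The second calculation.}
Let $V \subset \overline W$ be the preimage under $[c]$ of a general linear subspace of codimension $r$. By transversality $V$ is a closed manifold of dimension $r-1$, Poincar\'e dual to $e^r$. The set where $b_1 \cdots b_{2r} = 0$ has positive codimension, so by transversality to its strata it meets $V$ in dimension less than $r-1$. Since the $c_j$ lie in $E_t$, the manifold $V$ is stable under $\overline A = A/\langle \tau \rangle$. We claim that $\bar b_*[V] = 0$ in $H_{r-1}(\RP^{2r-1})$.

Let $\Delta \subset \RP^{2r-1}$ be the simplex of points with nonnegative coordinates. It meets each orbit of $\overline A$ exactly once. Triangulate $\Delta$ compatibly with its faces and with the semialgebraic set $\bar b(V) \cap \Delta$ (\cite{BCR98}, Section 9.2). After subdividing, its translates give an invariant triangulation of $\RP^{2r-1}$.

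The subcomplex $\bar b(V)$ has dimension at most $r-1$. The image of $[V]$ in its homology is therefore represented by a unique simplicial cycle $\zeta$, which must be invariant. No simplex of $\zeta$ lies in a coordinate hyperplane. So $\zeta = \nu C$, where $\nu$ is the sum of the elements of $\overline A$ and $C$ is the part of $\zeta$ in $\Delta$. Because $\zeta$ is a cycle, $\partial C$ lies in $\partial \Delta$.

Now $H_{r-1}(\Delta, \partial\Delta) = 0$, since $r-1 < \dim \Delta$. Hence $C = \partial C' + C''$ for chains $C'$ in $\Delta$ and $C''$ in $\partial \Delta$. Each simplex of $\partial\Delta$ is fixed by the sign change of some coordinate, which has order two in $\overline A$. It follows that $\nu C'' = 0$, so $\zeta = \partial(\nu C')$, proving the claim.

The class $\omega$ is pulled back along $\bar b$, so
\[ \langle e^r \omega^{r-1}, [\overline W] \rangle = \langle \omega^{r-1}, [V] \rangle = 0. \]
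This contradicts (\ref{one}) and (\ref{trade}).
\end{proof}

For the last step we recall a special case of the Cassels-Pfister subform theorem (\cite{Lam05}, X.4). Write $n\langle 1 \rangle$ for the sum of $n$ squares, regarded as a quadratic form. When $n$ is a power of two this is a Pfister form, so it is hyperbolic as soon as it is isotropic.

\begin{theorem}[Cassels and Pfister]\label{subform}
Let $n$ be a power of two, and suppose $n\langle 1 \rangle$ is anisotropic over a field $L$. Let $q$ be a nondegenerate form over $L$ of dimension at least three which represents $1$. If $n \langle 1 \rangle$ is isotropic over the function field of the quadric $q=0$, then $q$ is a subform of $n\langle 1 \rangle$.
\end{theorem}

\begin{proof}[{\bf Proof of Theorem~\ref{sharp}}]
Choose real numbers $\theta_1, \ldots, \theta_{2r}$ between $0$ and $1$ which are algebraically independent over $\Q$. Put $F_0 = \Q(a_1, \ldots, a_{2r}, \theta_1, \ldots, \theta_{2r}) \subset E$. Define $z = (z_1, \ldots, z_{4r}) \in K^{4r}$ by
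\[ z_j = \sqrt{\theta_j}\, \sqrt{-a_j}, \qquad z_{2r+j} = \sqrt{1-\theta_j}\, \sqrt{-a_j} \qquad (1 \le j \le 2r). \]
Then $\sum z_j^2 = -1$, and $F_0(z) = \Q(z)$ is a finite extension of $F_0$. It has transcendence degree $4r-1$ over $\Q$, so it is the function field of the quadric of $(4r+1)\langle 1 \rangle$. By Theorem~\ref{subform}, the form $4r\langle 1 \rangle$ is anisotropic over $F_0(z)$.

Suppose $F_0 \subset F_n \subset E$, where $F_n$ is finitely generated over $\Q$ and $4r\langle 1 \rangle$ is anisotropic over $F_n(z)$. Let $f$ be a nonzero sum of squares in $F_n$. We construct a field $F_{n+1} \supset F_n$ with the same properties in which $f$ is a sum of $3r$ squares.

By Proposition~\ref{smallp}, the affine quadric
\[ y_1^2 + \cdots + y_{3r}^2 = f \]
has a point over $E$. It is therefore rational over some finitely generated extension $F'$ of $F_n$ inside $E$. Substitute into a birational parametrization real numbers which are algebraically independent over $F'$. This gives a point $y \in E^{3r}$ of the quadric which is generic over $F_n$. Put $F_{n+1} = F_n(y)$. The quadric is geometrically integral and $F_n(z)$ is algebraic over $F_n$, so $F_{n+1}(z)$ is the function field over $F_n(z)$ of
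\[ q = 3r\langle 1 \rangle \perp \langle -f \rangle. \]
If $4r\langle 1 \rangle$ were isotropic over $F_{n+1}(z)$, then by Theorem~\ref{subform} it would contain $q$ over $F_n(z)$. By Witt cancellation, $-f$ would be a sum of $r$ squares in $F_n(z) \subset K$. Theorem~\ref{obstruction} rules this out.

The fields $F_n$ are countable, so we can order the steps in such a way that every nonzero sum of squares in every $F_n$ is eventually treated. Let $F = \bigcup F_n$. This is a subfield of $E$, hence real, and $p(F) \le 3r$. Over the finite extension $F(z)$ the form $4r\langle 1 \rangle$ is anisotropic, while $\sum z_j^2 = -1$. Thus $s(F(z)) = 4r$. The remaining assertions follow from Theorem~\ref{criterion} with $2^k = 2r$.
\end{proof}

These results do not give the exact maximum of $p(F(X))$ for a given value of $p(F)$. For $k \ge 2$, they show that the maximum over all fields with $p(F) < 2^k$ lies between $2^k+1$ and $2^{k+1}$, while the largest level of a nonreal finite extension of such a field is exactly $2^k$.

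\end{document}
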